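\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Dynamical stability of cylindrical singularities of Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that neckpinches and bubble sheets are stable singularities of Ricci flow in every dimension, with no assumption of symmetry or of curvature sign. On a closed manifold, the initial metrics whose flow is of Type I and has only cylindrical singularities form a $C^0$-open set. So do those whose singularities are moreover nondegenerate, and on every closed $n$-manifold each cylinder $\Sph^p\times\R^{n-p}$, $2\leqslant p\leqslant n-1$, arises from a nonempty open set. We also prove that Type I ancient flows coming out of a cylinder are cylinders. These results rest on a persistence principle: under a Type I bound, a point which looks cylindrical once does so at all later times.
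\end{abstract}

\maketitle

\section*{Introduction}

A theory of \emph{generic Ricci flow} needs two facts: unstable singularities should disappear when the initial metric is perturbed, and stable ones should survive. This paper is about the second. Naff and Ozuch \cite[Question 2]{no25b} ask whether the nonflat, simply connected, linearly stable shrinking solitons of dimension four are exactly $\Sph^4$, $\Sph^3\times\R$, $\Sph^2\times\R^2$ and the blowdown soliton of Feldman, Ilmanen and Knopf. For such a list to describe open sets of flows, its members must be stable under the \emph{nonlinear} equation. For $\Sph^4$ this goes back to Hamilton \cite{ham86}. For the blowdown soliton it was recently proved by Kim and Ozuch \cite{ko26}.

Cylinders behave differently. Their linearized flow has neutral and growing modes which do not come from symmetries, and they have no region of decaying curvature to shield the singularity. In fact, a flow may be very close to a cylinder on a very large set and still form a Type II singularity \cite{aik15}.\\

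\noindent\textbf{Question} (Dynamical stability of cylinders)\textbf{.} \textit{Which cylindrical singularities survive all small perturbations of the initial metric? Does the bubble sheet $\Sph^2\times\R^2$ form from an open set of metrics?}\\

Pinching has been established for classes of warped products \cite{sim00,ak04,ak07,ciks22}. In dimension three, and under positive isotropic curvature, canonical neighborhood theorems control necks without symmetry \cite{p02,ham97,bre19}. They rely on curvature pinching which is not available near a general cylinder. The rigidity and uniqueness theorems of \cite{cm25,lz23,fl25,li26} describe a given flow at a given singular point, rather than nearby flows. For mean curvature flow, the stability of nondegenerate cylindrical singularities is known \cite{sx26,cds26}.

In this paper we show that, in every dimension, all Type I flows with only cylindrical singularities are stable.

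\subsection*{Stability of cylindrical singularities}

Let $(N^p,g_N)$ be a closed connected Einstein manifold with $\Ric=\frac12g_N$. We assume that $N$ is a round sphere, or that $\Delta+2\Rm$ is negative definite on the symmetric $2$-tensors $L^2$-orthogonal to $g_N$. This is strict linear stability in the sense of \cite{chi04}. A \emph{cylinder} is a product
\[
\cC=N\times\R^k,\qquad g_\cC=g_N+dy^2,\qquad k\geqslant0,
\]
and we write $\cC_R=\{|y|\leqslant R\}$. We fix a finite family of cylinders of dimension $n$, for instance all the $\Sph^p\times\R^{n-p}$. Constants may depend on this family.

A point $x$ of $(M^n,g)$ is \emph{$\eps$-cylindrical at scale $r$} if, for some $\cC$ in the family, there is a local diffeomorphism $\varphi$ from a neighborhood of $\cC_{1/\eps}$ to $M$ with
\[
x\in\varphi(N\times\{0\}),\qquad \|r^{-2}\varphi^*g-g_\cC\|_{C^{\lfloor1/\eps\rfloor}(\cC_{1/\eps})}<\eps .
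\]
We call $\varphi$ a \emph{chart}. It need not be injective, so quotients of cylinders are included. Along a flow, we say that $(x,t)$ is $\eps$-cylindrical if $x$ is so for $g(t)$, at some scale.

A maximal Ricci flow $g(t)$, $t\in[0,T)$, on a closed manifold is of \emph{Type I} if $T<\infty$ and $(T-t)|\Rm|$ is bounded. A point $x$ is \emph{singular} if the curvature is unbounded on $U\times[0,T)$ for every neighborhood $U$ of $x$. A singular point is \emph{cylindrical} if $(x,t_i)$ is $\eps_i$-cylindrical for some $t_i\to T$ and $\eps_i\to0$. For a Type I flow, this holds if one tangent flow at $x$ is a cylinder or a smooth quotient of one.

\begin{theorem}[Stability of cylindrical singularities]\label{thm:open}
On a closed manifold, the set of smooth metrics whose Ricci flow is of Type I and has only cylindrical singular points is open in the $C^0$ topology.
\end{theorem}

We deduce this from a criterion which involves only the initial metric.

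\begin{theorem}[Cylindrical regions remain cylindrical]\label{thm:region}
There is a constant $A_*$, and for every $\delta>0$ there is $\eps>0$, with the following property. Let $(M,g)$ be closed with $\max|\Rm|=1$, and suppose that every point where $|\Rm|\geqslant\eps$ is $\eps$-cylindrical. Then the maximal Ricci flow $g(t)$, $t\in[0,T)$, starting at $g$ satisfies:
\begin{enumerate}
\item $T\leqslant A_*$ and $|\Rm|\leqslant A_*/(T-t)$.
\item If $|\Rm|(x,0)\geqslant\eps$, then $(x,t)$ is $\delta$-cylindrical for all $t$. Otherwise $|\Rm|(x,t)\leqslant\delta$ for all $t$.
\item Every singular point is cylindrical.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm:region} applies to Riemannian submersions with totally geodesic round fibers of dimension at least two, once the fibers are scaled down enough. Theorem \ref{thm:open} applies to every K\"ahler--Ricci flow on a compact surface whose singularities are all modeled on $\mathbb{CP}^1\times\mathbb C$, since these flows are of Type I \cite{cchz26}. Their behavior therefore survives non-K\"ahler perturbations.
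\end{remark}

\subsection*{Stability of nondegenerate singularities}

The profile found by Angenent and Knopf \cite{ak07} under rotational symmetry has the following general form.

\begin{theorem}\label{thm:nondeg}
Let $M^n$ be closed.
\begin{enumerate}
\item Let $x$ be a cylindrical singular point of a Type I flow on $M$, and let $\tau=-\log(T-t)$. There are a cylinder $\cC=N\times\R^k$, an integer $0\leqslant q\leqslant k$, and charts $\varphi_t$ at $x$ such that, in $C^2_{\rm loc}(\cC)$ as $t\to T$,
\[
(T-t)^{-1}\varphi_t^*g(t)=g_\cC+\frac1{4\tau}\sum_{i=1}^q(y_i^2-2)\,g_N+o\Big(\frac1\tau\Big).
\]
We call $x$ \emph{nondegenerate} if $q=k$.
\item A nondegenerate point $x$ is isolated: all singular points $x'$ near $x$ satisfy $d_{g(t)}(x,x')\leqslant C\sqrt{T-t}$.
\item The set of metrics whose flow is of Type I and has only nondegenerate cylindrical singular points is $C^0$-open.
\item For every $2\leqslant p\leqslant n-1$, this set has a nonempty $C^0$-open subset on which every singular point is modeled on $\Sph^p\times\R^{n-p}$ or a quotient of it.
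\end{enumerate}
\end{theorem}

\begin{remark}
In the examples constructed for (4) the charts are embeddings, so no quotient occurs. With \cite{ham86,ko26}, it follows that each of the four solitons in \cite[Question 2]{no25b} arises from an open set of initial metrics. Our results concern the first singular time, and we make no claim about density.
\end{remark}

\subsection*{Persistence of cylindrical points}

The theorems above come from the following local statement, which needs no noncollapsing assumption.

\begin{theorem}[Persistence]\label{thm:persist}
For every $A$ there is $\eps_0>0$, and for every $\delta>0$ there is $\eps\in(0,\eps_0]$, with the following property. Let $g(t)$, $t\in[-1,0)$, be a complete Ricci flow with $|\Rm|\leqslant A/|t|$, and let $(x,-1)$ be $\eps_0$-cylindrical.
\begin{enumerate}
\item If $(x,-1)$ is $\eps$-cylindrical, then $(x,t)$ is $\delta$-cylindrical for all $t\in[-1,0)$.
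\item If $\scal(x,t)\geqslant1/\eps$, then $(x,t)$ is $\delta$-cylindrical.
\item One has $\scal(x,t)>0$ for all $t$. Either $\scal(x,t)\to\infty$ as $t\to0$, or the curvature stays bounded near $x$.
\end{enumerate}
The cylinder in (1) and (2) is the same as at time $-1$.
\end{theorem}

\begin{corollary}[Liouville theorem]\label{cor:liouville}
Let $g(t)$, $t<0$, be a complete connected ancient Ricci flow with $|\Rm|\leqslant A/|t|$. If $(x,t_i)$ is $\eps_0(A)$-cylindrical for some $x$ and some $t_i\to-\infty$, then $g(t)$ is a quotient of a shrinking cylinder.
\end{corollary}

The mechanism is as follows. Near a cylindrical point, the squared radius of the fiber is approximately a quadratic polynomial in $y$, and this polynomial predicts the time at which each fiber disappears. Under a Type I bound, no fiber can disappear before time $0$. This forces the linear coefficient, which is the growing mode, to be small. It also forces the quadratic coefficient $b$ to be almost nonnegative, and for this sign the equation $\dot b=-4b^2$ is damping.

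Excluding a mode by moving the center and detecting an earlier blowup is an idea of Merle and Zaag \cite{mz98} for semilinear heat equations, where it also leads to stability \cite{fmz00}. Cutting off at a radius tied to the size of the perturbation is in the spirit of \cite{cm25,bl25}, and a finite-dimensional adjustment of gauge and scale is used in \cite{ko26}.

\section{The rescaled flow near a cylinder}

In this section we state our key estimate, which describes the flow near a cylinder over one interval of rescaled time. Its derivation is in Appendix \ref{app}. Fix $\cC=N\times\R^k$, and let $f=|y|^2/4$ and $\rho=(1+|y|^2)^{1/2}$. We use the following ingredients.

\begin{itemize}
\item The operator $L_f=\Delta_f+2\Rm$ on symmetric $2$-tensors has discrete spectrum in $L^2_f=L^2(e^{-f}d\mu)$. Let $V$ be the sum of its eigenspaces with nonnegative eigenvalue, and $\Pi$ the orthogonal projection onto $V$.
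\item There is an orthogonal splitting $V=V_1\oplus V_2$. The space $V_1$ consists of the tensors $P_{a,b}\,g_N$, where
\[
P_{a,b}(y)=a\cdot y+y\cdot by-2\operatorname{tr}b,\qquad a\in\R^k,\quad b\in\operatorname{Sym}^2\R^k .
\]
The $a$-modes have eigenvalue $\frac12$ and the $b$-modes have eigenvalue $0$. We write $|b|$ for the operator norm.
\item The space $V_2$ consists of the tensors $\lambda g_\cC-\Lie_Xg_\cC$ with $\lambda\in\R$ and $X\in\mathfrak X$. Here $\mathfrak X$ is spanned by the symmetric linear vector fields on $\R^k$ and, if $N$ is a sphere, the gradients of its first eigenfunctions.
\item Let $\|h\|=\sup\rho^{-m}\sum_{l\leqslant3}|\nabla^lh|$. One can fix $m\geqslant24$ and a step length $\ell$ with $e^{\ell/2}\geqslant32$ such that
\begin{equation}\label{eq:contract}
\|e^{\ell L_f}s\|\leqslant\tfrac1{10}\|s\|\qquad\text{whenever }\Pi s=0.
\end{equation}
\item For small $\delta>0$, let $R(\delta)=\delta^{-3/(5m)}$ and $\chi_\delta=\chi(|y|/R(\delta))$. Here $\chi$ is a fixed cutoff equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. Then
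\begin{equation}\label{eq:cut}
\|(1-\chi_\delta)P_{a,b}\,g_N\|\leqslant C(|a|+|b|)\,\delta^{11/20},\qquad \|\Pi((1-\chi_\delta)h)\|\leqslant C\delta^{10}\|h\| .
\end{equation}
\end{itemize}

Consider a complete Ricci flow on a time interval $[t_0,0)$ with
\begin{equation}\label{eq:typeI}
|\nabla^l\Rm|\leqslant A_l\,|t|^{-1-l/2},\qquad l\geqslant0 .
\end{equation}
Constants and smallness thresholds may now depend on the $A_l$, but not on the flow. A \emph{state of size $\delta$} consists of a time $t$, a scale $r$ and a local diffeomorphism $\varphi:\cC_{R(\delta)}\to M$ such that the decomposition
\[
h:=\chi_\delta\,\big(r^{-2}\varphi^*g(t)-g_\cC\big)=P_{a,b}\,g_N+s,\qquad s\perp V_1,
\]
satisfies
\begin{equation}\label{eq:state}
|a|\leqslant\delta,\qquad|b|\leqslant\delta,\qquad\|s\|\leqslant\delta^{3/2},\qquad\|\Pi s\|\leqslant\delta^2 .
\end{equation}
The state is \emph{centered} at each point of $\varphi(N\times\{0\})$. The choice of $R(\delta)$ gives
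\begin{equation}\label{eq:sup}
\|h\|_{C^3(\cC)}\leqslant C\delta^{9/10}.
\end{equation}
The \emph{predicted singular time} of the state is $\Theta=t+r^2$. We set
\[
c=\Theta/r^2<1,\qquad c_*=\tfrac12e^{-\ell}.
\]

\begin{proposition}\label{prop:step}
Consider a state of sufficiently small size $\delta$, centered at $x$, with $c\leqslant c_*$. Let $\delta'\in[\delta/2,e^\ell\delta]$. At the time $t'=\Theta-e^{-\ell}r^2$ there are a scale $r'$ and a local diffeomorphism $\varphi':\cC_{R(\delta')}\to M$, centered at $x$, whose associated quantities satisfy
\begin{align}
|\Theta'-\Theta|&\leqslant C\delta^{9/5}r^2,\label{eq:Theta}\\
|a'-e^{\ell/2}a|&\leqslant C\delta^{9/5},\label{eq:a}\\
|b'-(b-4\ell b^2)|&\leqslant C\delta|a|+C\delta^{12/5},\label{eq:b}\\
\|s'\|<(\delta')^{3/2},\quad\|\Pi s'\|&<(\delta')^2,\quad|\nabla^lh'|\leqslant C_l\,\delta^{9/10}\ \text{ for all }l.\label{eq:s}
\end{align}
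Moreover $\varphi'=\varphi\circ F$, where $F$ is an embedding within distance $C\delta^{9/10}$ of the map $(z,y)\mapsto(z,e^{-\ell/2}y)$.
\end{proposition}

Thus we obtain a state of size $\delta'$ as soon as $|a'|,|b'|\leqslant\delta'$. This always holds for $\delta'=e^{3\ell/5}\delta$. Note also that \eqref{eq:Theta} means $(r')^2=e^{-\ell}r^2(1+O(\delta^{9/5}))$.

We will also need to move the center of a state.

\begin{lemma}\label{lem:recenter}
Consider a state of small size $\delta$, and let $|y_0|\leqslant1$. At the same time there is a state of size $\hat\delta=C\delta^{3/4}$, centered at the points of $\varphi(N\times\{y_0\})$, with
\[
\hat\Theta=\Theta+r^2(a\cdot y_0+y_0\cdot by_0),\qquad|\hat b-b|\leqslant C\delta^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $\mu=a\cdot y_0+y_0\cdot by_0$, so that $P_{a,b}(y_0+y)=\mu+P_{a+2by_0,b}(y)$. Set $\hat r^2=(1+\mu)r^2$ and $\hat\varphi(z,y)=\varphi(z,y_0+\sqrt{1+\mu}\,y)$. Since $R(\hat\delta)\ll R(\delta)$, on $\cC_{R(\hat\delta)}$ we have
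\[
\hat r^{-2}\hat\varphi^*g(t)-g_\cC=P_{a+2by_0,b}\,g_N+O(\delta^{3/2})
\]
in the norm $\|\cdot\|$. By \eqref{eq:cut}, the conditions \eqref{eq:state} hold for $\hat\delta$ if $C$ is large.
\end{proof}

\section{Persistence of cylindrical points}

\subsection{Two consequences of the Type I bound}

The first lemma plays the role of pseudolocality.

\begin{lemma}\label{lem:low}
For every $A$ there is $\eta_0>0$ with the following property. Let $g(t)$, $t\in[-1,0)$, be a complete Ricci flow with $|\Rm|\leqslant A/|t|$, and let $0<\eta\leqslant\eta_0$. If $|\Rm|\leqslant\eta$ on $B(x,\eta^{-1/4})$ at time $-1$, then $|\Rm|(x,t)\leqslant4\eta$ for all $t$.
\end{lemma}

\begin{proof}
We work with the metrics $|t|^{-1}g(t)$ and the time $\tau=-\log|t|$. Their curvature norm $u\leqslant A$ satisfies $(\partial_\tau-\Delta+1)u\leqslant c_nu^2$. By \cite[Lemma 8.3]{p02}, their distance $d$ from $x$ satisfies $(\partial_\tau-\Delta)d\geqslant d/2-C$ in the barrier sense where $d\geqslant1$. Let $\varrho$ be a smooth nondecreasing function of $d$, equal to $1$ for $d\leqslant1$ and to $d$ for $d\geqslant2$. Fix $\mu=\max(8,8c_nA)$. For some $C_1\geqslant1$,
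\[
(\partial_\tau-\Delta+1)(e^{-2\tau}\varrho^\mu)\geqslant e^{-2\tau}\big(\tfrac\mu4\varrho^\mu-C_1\big).
\]
Let $w_1=\eta e^{-\tau}(3-e^{-\tau})$ and $w_2=\eta e^{-2\tau}\varrho^\mu/(2C_1)$. Then
\[
(\partial_\tau-\Delta+1)(w_1+w_2)\geqslant\tfrac\eta2e^{-2\tau}+\tfrac\mu4w_2 .
\]
If $\eta_0$ is small, then $u<w_1+w_2$ at $\tau=0$. The function $w_2$ is proper, so if this inequality fails later, there is a first point of equality. There $w_2\leqslant A$, hence
\[
c_nu^2\leqslant18c_n\eta^2e^{-2\tau}+2c_nAw_2<\tfrac\eta2e^{-2\tau}+\tfrac\mu4w_2 .
\]
This contradicts the maximum principle. Thus $u(x,\tau)\leqslant4\eta e^{-\tau}$.
\end{proof}

\begin{lemma}\label{lem:finite}
For all $A,\delta>0$ and $\sigma\in(0,1)$ there is $\eps>0$ with the following property. Let $g(t)$, $t\in[t_0,0)$, be a complete Ricci flow with $|\Rm|\leqslant A/|t|$. Let $(x,t_0)$ be $\eps$-cylindrical at scale $r$ with chart $\varphi$, and let $\Theta=t_0+r^2$. Then for every $t\in[t_0,0)$ with $\Theta-t\geqslant\sigma r^2$, the metric $r^{-2}\varphi^*g(t)$ is $\delta$-close in $C^{\lfloor1/\delta\rfloor}(\cC_{1/\delta})$ to $r^{-2}(\Theta-t)g_N+dy^2$, and $(x,t)$ is $\delta$-cylindrical at scale $\sqrt{\Theta-t}$.
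\end{lemma}

\begin{proof}
The second conclusion follows from the first, for a smaller $\delta$, by dilating $y$. For the first, take a sequence with $\eps_i\to0$. After rescaling and translating time, $r=1$ and the flows are defined on $[0,T_i)$ with $|\Rm|\leqslant A/(T_i-t)$. The $T_i$ are bounded, and we may assume $T_i\to T_\infty$.

Suppose that $t_i\leqslant1-\sigma$, and that for every $D$ and all large $i$ the flows $\varphi_i^*g_i(t)$ have curvature bounded on $\cC_D\times[0,t_i)$ by a constant independent of $D$. The local derivative estimates with initial bounds \cite[Theorem 3.29]{mt07} then give smooth subsequential limits. These are complete, have bounded curvature and start at $g_\cC$, so they equal $(1-t)g_N+dy^2$ by uniqueness \cite{cz06}. It is therefore enough to obtain such a bound up to the time $\min(T_i,1-\sigma)$.

If $T_\infty>1-\sigma$, the bound holds by hypothesis. Otherwise, fix a small $\kappa>0$ and let $t_i=\max(0,T_i-\kappa)$. The previous paragraph applies on $[0,t_i]$ and gives $|\Rm|\leqslant C/\sigma$ on $\varphi_i(\cC_D)$ at time $t_i$. Now rescale $[t_i,T_i)$ to $[-1,0)$ and apply Lemma \ref{lem:low} with $\eta=C(T_i-t_i)/\sigma\leqslant\eta_0$. The required balls have bounded radius before rescaling. We obtain $|\Rm|\leqslant4C/\sigma$ on $\varphi_i(\cC_{D-C'})$ up to time $T_i$, with $C'$ independent of $D$.
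\end{proof}

\subsection{No fiber disappears early}

We return to flows satisfying \eqref{eq:typeI}.

\begin{lemma}\label{lem:positive}
Let $\gamma>0$. Every state whose size $\delta$ is sufficiently small in terms of $\gamma$ satisfies
\[
c+a\cdot y_0+y_0\cdot by_0>-\gamma\delta\qquad\text{for all }|y_0|\leqslant1 .
\]
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{lem:recenter} gives a state of size $\delta_0=C\delta^{3/4}$ with $\Theta_0\leqslant-\gamma\delta r^2$. Let $J$ be the first integer with $e^{-\ell J}\leqslant\delta^{11/10}$. We apply Proposition \ref{prop:step} $J$ times, with sizes
\[
\delta_j=e^{3\ell j/5}\delta_0\leqslant C\delta^{9/100}.
\]
Inductively we have $r_j^2\leqslant2e^{-\ell j}r^2$, and
\[
|\Theta_j-\Theta_0|\leqslant Cr^2\sum_{i<J}e^{-\ell i}\delta_i^{9/5}\leqslant Cr^2\delta^{27/20}e^{2\ell J/25}\leqslant Cr^2\delta^{5/4}.
\]
Hence $\Theta_j\leqslant-\frac12\gamma\delta r^2$. In particular $c_j<0$, so each step is allowed. At the center of the last state, \eqref{eq:sup} gives $\scal\geqslant p/(4r_J^2)$. Since $|t_J|\geqslant|\Theta_J|$, we find
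\[
|t_J|\,\scal\geqslant\tfrac p{16}\gamma\,\delta^{-1/10}.
\]
This contradicts \eqref{eq:typeI} when $\delta$ is small.
\end{proof}

\subsection{The iteration}

\begin{proposition}\label{prop:iterate}
Every state of sufficiently small size $\delta_0$ can be continued by Proposition \ref{prop:step} to a sequence of states with the same center and with sizes
\begin{equation}\label{eq:sizes}
\delta_j\leqslant C\min(\delta_0,1/j)^{1/3}.
\end{equation}
The sequence stops at the first index $J$ with $c_J>c_*$. If it never stops, then $t_j\to0$ and, for all $j$,
\begin{equation}\label{eq:singular}
\delta_{j+1}=\delta_j-\ell\delta_j^2,\qquad|a_j|+|c_j|\leqslant C\delta_j^{9/5},\qquad|b_{j+1}-(b_j-4\ell b_j^2)|\leqslant C\delta_j^{12/5}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\gamma>0$ so small that $3\sqrt\gamma\,e^{\ell/2}\leqslant\frac14$ and $3C\sqrt\gamma\leqslant\ell$, where $C$ is the constant in \eqref{eq:b}. There are two regimes.

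\emph{First regime: $c_j\leqslant\gamma\delta_j$.} Lemma \ref{lem:positive} gives $a_j\cdot y_0+y_0\cdot b_jy_0>-2\gamma\delta_j$ for $|y_0|\leqslant1$. We use this for $\pm y_0$, first with $|y_0|=1$ and then with $|y_0|=\sqrt\gamma$, and find
\[
b_j\geqslant-2\gamma\delta_j,\qquad|a_j|\leqslant3\sqrt\gamma\,\delta_j .
\]
The function $\beta\mapsto\beta-4\ell\beta^2$ is increasing on $[-\delta_j,\delta_j]$. So \eqref{eq:a} and \eqref{eq:b} give
\[
|a_{j+1}|\leqslant\tfrac12\delta_j,\qquad-\tfrac12\delta_j\leqslant b_{j+1}\leqslant\delta_j-3\ell\delta_j^2+C\delta_j^{12/5}.
\]
We may therefore take $\delta_{j+1}=\delta_j-\ell\delta_j^2$. While this regime lasts, $\delta_j\leqslant(\delta_0^{-1}+\ell j)^{-1}$.

\emph{Second regime: $\gamma\delta_j<c_j\leqslant c_*$.} We take $\delta_{j+1}=e^{3\ell/5}\delta_j$. By \eqref{eq:Theta}, $c_{j+1}\geqslant e^{9\ell/10}c_j$, so the first regime never returns. Let $j_1$ be the first index with $c_{j_1}>\gamma\delta_{j_1}$. Every state has $c<1$, so $\gamma\delta_{j_1}e^{9\ell i/10}<1$ whenever the state $j_1+i$ exists. This gives the two bounds
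\[
\delta_{j_1+i}\leqslant\gamma^{-2/3}\delta_{j_1}^{1/3},\qquad\delta_{j_1+i}\leqslant\gamma^{-1}e^{-3\ell i/10}.
\]
The first shows that all sizes stay small, so the construction can continue. To get \eqref{eq:sizes}, use the first bound when $j_1\geqslant j/2$, and both when $j_1<j/2$.

If the sequence never stops, it stays in the first regime. Then $r_j\to0$ geometrically and the curvature at the center blows up, so $t_j\to0$ and $\Theta_j\to0$. Summing \eqref{eq:Theta} from $j$ to infinity bounds $c_j$. Since $a_j$ is bounded, solving \eqref{eq:a} backward from infinity bounds $a_j$. The last estimate then follows from \eqref{eq:b}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:persist}]
Let $r$ be the scale of the chart at time $-1$. If $\eps_0$ is small, then $r^2>\frac34$. Indeed, otherwise Lemma \ref{lem:finite} with a small $\sigma=\sigma(A)$ gives $|\Rm|>4A$ at a time $t\leqslant-\frac14$. By the same lemma with $\sigma=\frac13$, the point $(x,t)$ is $\eps'$-cylindrical for $t\leqslant-\frac12$, where $\eps'$ tends to $0$ with the initial error.

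On $[-\frac12,0)$, Shi's estimates give \eqref{eq:typeI}. The chart at time $-\frac12$ is a state of size $\delta_0=C\sqrt{\eps'}$, with $r_0^2\geqslant\frac14$. Continue it by Proposition \ref{prop:iterate}. By \eqref{eq:s}, the error with which $(x,t_j)$ is cylindrical tends to $0$ with $\delta_j$.

Every $t\geqslant-\frac12$ lies in an interval $[t_j,t_{j+1}]$, or in $[t_j,0)$ with $j=J$. In both cases $\Theta_j-t\geqslant c_*r_j^2$. By Lemma \ref{lem:finite}, $(x,t)$ is $\delta$-cylindrical provided $\delta_j$ is small enough, and $\scal(x,t)$ is comparable to $r_j^{-2}$. Now (1) follows from \eqref{eq:sizes}. So does (2), because $r_j^2\geqslant\frac14e^{-2\ell j}$ shows that large scalar curvature forces $j$ to be large.

If the sequence never stops, then $\scal(x,t)\to\infty$. If it stops at $J$, then Lemma \ref{lem:finite} bounds the curvature on $\varphi_J(\cC_1)$ up to time $0$. This proves (3).
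\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:liouville}]
Fix $t<0$ and apply Theorem \ref{thm:persist} to the flow rescaled by $|t_i|^{-1}$. By (3), $\scal(x,t)>0$, so $|t_i|\scal(x,t)\to\infty$. By (2), $(x,t)$ is $\delta$-cylindrical for every $\delta>0$. The charts subconverge to a local isometry from a rescaled cylinder to $(M,g(t))$, and such a map is a covering. By uniqueness \cite{cz06}, the lifted flow is a shrinking cylinder from time $t$ on.
\end{proof}

\section{Stability of cylindrical singularities}

Theorem \ref{thm:persist} turns a Type I bound into cylindrical geometry. Conversely, cylindrical geometry gives a Type I bound with a universal constant. We now combine the two.

\begin{proof}[Proof of Theorem \ref{thm:region}]
Recall that $\partial_t\scal=\Delta\scal+2|\Ric|^2$. Hence we can fix $\delta_1>0$ and $K$ such that, at every $\delta_1$-cylindrical point of a Ricci flow,
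\begin{equation}\label{eq:ode}
|\Rm|\leqslant K\,\scal,\qquad\partial_t\scal\geqslant\tfrac1n\scal^2 .
\end{equation}
Fix $\theta\in(0,1)$ such that $\scal\geqslant1/K$ implies $|\Rm|\geqslant\theta$. We may assume $\delta<\frac12\min(\delta_1,\theta)$. Let $t_1\leqslant T$ be maximal such that, on $[0,t_1)$, every point with $|\Rm|\geqslant\theta$ is $\delta_1$-cylindrical. By continuity, $t_1>0$.

Suppose $|\Rm|(x,t)\geqslant1$ with $t<t_1$. By \eqref{eq:ode}, $\scal(x,\cdot)$ stays above $1/K$ on $[t,t_1)$, and so \eqref{eq:ode} holds on this whole interval. Integrating gives $\scal(x,t)\leqslant n/(t_1-t)$. Applied at a maximum of the initial curvature, this yields $t_1\leqslant A_*:=nK$. It follows that
\[
|\Rm|\leqslant\frac{A_*}{t_1-t}\qquad\text{on }M\times[0,t_1).
\]

We can now apply the results of the previous section on $[0,t_1)$, after rescaling. If $\eps$ is small and $|\Rm|(x,0)\geqslant\eps$, then $(x,t)$ is $\delta$-cylindrical for all $t<t_1$ by Theorem \ref{thm:persist}(1).

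Suppose instead that $|\Rm|(x,0)<\eps$. Then $|\Rm|\leqslant C\eps$ on $B(x,1/(C\eps))$ at time $0$. Indeed, a point of this ball with $|\Rm|\geqslant\eps$ has a chart whose scale is bounded below, so its image contains $x$, and the curvature is comparable throughout a chart. Lemma \ref{lem:low} with $\eta=C\eps t_1$ gives $|\Rm|(x,t)\leqslant4C\eps\leqslant\delta$ for all $t<t_1$.

Thus (2) holds on $[0,t_1)$. In particular, every point with $|\Rm|\geqslant\theta/2$ is $\delta_1/2$-cylindrical there. If $t_1<T$, the flow is smooth across $t_1$, and the property defining $t_1$ persists a little longer. Hence $t_1=T$, which proves (1) and (2).

The curvature stays bounded on the open set $\{|\Rm|(\cdot,0)<\eps\}$. So every singular point is initially $\eps$-cylindrical, and (3) follows from Theorem \ref{thm:persist}(2) and (3).
\end{proof}

We use the following standard consequence of the Ricci--DeTurck flow with rough data \cite{sim02,kl12}. If smooth metrics $g'$ converge to a smooth metric $g$ in $C^0$, then, up to time-independent diffeomorphisms, their flows converge smoothly to $g(t)$ on compact subintervals of $(0,T)$. In particular, their singular times satisfy $\liminf T'\geqslant T$.

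\begin{proof}[Proof of Theorem \ref{thm:open}]
Let $g(t)$ be of Type I with only cylindrical singular points, and let $\eps$ be given by Theorem \ref{thm:region} for $\delta=1$. Being $\eps'$-cylindrical is an open condition on the point. So, by Theorem \ref{thm:persist}(1), every singular point has a neighborhood whose points are $\eps/2$-cylindrical at all times close to $T$. Finitely many of these neighborhoods cover the compact singular set. Outside their union the curvature is bounded, while $\max|\Rm|\to\infty$.

Hence, at some time $t_0<T$, every point with $|\Rm|\geqslant\frac\eps2\max|\Rm|$ is $\eps/2$-cylindrical. If $g'$ is $C^0$-close to $g(0)$, then $g'(t_0)$ satisfies the hypothesis of Theorem \ref{thm:region} after rescaling. That theorem concludes the proof.
\end{proof}

\section{Stability of nondegenerate singularities}

Whenever we use states, we translate time so that the singular time is $0$. Consider a state of small size with $c\leqslant c_*$, centered at a singular point. The sequence of Proposition \ref{prop:iterate} never stops, since otherwise \eqref{eq:s} and Lemma \ref{lem:finite} would bound the curvature near that point. So \eqref{eq:singular} holds, and
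\begin{equation}\label{eq:asymp}
\delta_j=\frac{1+o(1)}{\ell j},\qquad-\log|t_j|=\ell j+O(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}(1) and (2)]
The proof of Theorem \ref{thm:persist} provides an infinite sequence of states centered at $x$. Let $\beta_j$ be the $i$-th eigenvalue of $b_j$. By \eqref{eq:singular} and Weyl's inequality,
\begin{equation}\label{eq:beta}
|\beta_{j+1}-(\beta_j-4\ell\beta_j^2)|\leqslant C\delta_j^{12/5}.
\end{equation}
The bounded sequence $\xi_j=4\ell j\beta_j$ therefore satisfies
\[
\xi_{j+1}-\xi_j=\frac{\xi_j-\xi_j^2}j+O(j^{-7/5}).
\]
The increments tend to $0$. On a compact interval avoiding $0$ and $1$, they eventually have a fixed sign and size comparable to $1/j$. Hence $\xi_j$ converges to $0$ or to $1$. Let $q$ be the number of eigenvalues for which the limit is $1$.

After a rotation of $\R^k$ diagonalizing $b_j$, the expansion in (1) at the times $t_j$ follows from \eqref{eq:state}, \eqref{eq:singular} and \eqref{eq:asymp}. At intermediate times it follows from Remark \ref{rem:intermediate}. The expansion shows that exactly $q$ eigenvalues of $\tau(T-t)\Ric$ at $x$ tend to $-p/4$. So $q$ does not depend on the sequence of states.

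For (2), let $x$ be nondegenerate. For large $j$ we have $b_j=(\frac14+o(1))\delta_j\operatorname{Id}$. Let $x'\in\varphi_j(N\times\{y_0\})$ be singular, with $|y_0|\leqslant1$. Apply \eqref{eq:singular} both to the state $j$ and to the state centered at $x'$ given by Lemma \ref{lem:recenter}. We obtain
\[
y_0\cdot b_jy_0\leqslant C\big(\delta_j^{3/4}\big)^{9/5}=o(\delta_j).
\]
So $|y_0|=o(1)$, and the last statement of Proposition \ref{prop:step} gives $x'\in\varphi_{j+1}(\cC_1)$. By induction $x'\in\varphi_i(\cC_1)$ for all $i\geqslant j$. Since the metrics $g(t)$, $t\in[t_i,t_{i+1}]$, are uniformly equivalent, this proves (2).
\end{proof}

Nondegeneracy can be read from a single state.

\begin{lemma}\label{lem:nondeg}
Consider a state of sufficiently small size $\delta$ with $c\leqslant c_*/2$ and $b\geqslant\delta/8$. Then every singular point of $\varphi(\cC_1)$ is cylindrical and nondegenerate.
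\end{lemma}

\begin{proof}
Recenter at the singular point by Lemma \ref{lem:recenter} and iterate. The sizes satisfy $\delta_0=C\delta^{3/4}$ and $\delta_j\leqslant(\delta_0^{-1}+\ell j)^{-1}$. Let $\beta_j$ be the least eigenvalue of $b_j$. With $C$ as in \eqref{eq:beta}, set
\[
w_j=\frac1{16(\delta^{-1}+\ell j)},\qquad E_j=C\sum_{i\geqslant j}\delta_i^{12/5}\leqslant C'\delta_j^{7/5}.
\]
Since $E_j\leqslant C''\min(\delta^{21/20},j^{-7/5})$, we have $E_j\leqslant w_j/2$ for all $j$ if $\delta$ is small. Also $w_j-w_{j+1}\geqslant9\ell w_j^2$, and $\beta_0\geqslant\delta/8-C\delta^{3/2}\geqslant w_0+E_0$. If $\beta_j\geqslant w_j+E_j$, then \eqref{eq:beta} gives
\[
\beta_{j+1}\geqslant w_j-4\ell\big(\tfrac32w_j\big)^2+E_{j+1}\geqslant w_{j+1}+E_{j+1}.
\]
Thus $\liminf4\ell j\beta_j\geqslant\frac14$, and the limit must be $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}(3) and (4)]
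Let $g$ belong to the set in (3). By the proof of Theorem \ref{thm:open}, there is $t_0<T$ such that the flows of all nearby metrics $g'$ satisfy $|\Rm|\leqslant A_*/(T'-t)$ on $[t_0,T')$, with $T'$ bounded. Hence they satisfy \eqref{eq:typeI}, with uniform constants, after the time $(t_0+T)/2$.

For each singular point of $g(t)$, choose a late state in its sequence. Then the inequalities \eqref{eq:state}, $b\geqslant\delta/8$ and $c\leqslant c_*/2$ are all strict. The interiors of finitely many of the sets $\varphi(\cC_1)$ cover the singular set. Call their union $U$. If $g'$ is close enough to $g$, the same charts are states for $g'(t)$ satisfying the same inequalities. For the bound on $c$, this uses $\liminf T'\geqslant T$.

Next apply Theorem \ref{thm:region}(2) at a time so late that $|\Rm|<\frac\eps2\max|\Rm|$ outside $U$ for the flow of $g$. It shows that all singular points of $g'(t)$ lie in $U$ when $g'$ is close to $g$. They are nondegenerate by Lemma \ref{lem:nondeg}, and they are modeled on the same cylinders as those of $g(t)$. This proves (3).

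For (4), let $N=\Sph^p$ and $k=n-p$. Embed $\cC_3$ in a coordinate ball of $M$. Take a metric which is fixed outside $\cC_2$ and equals $dy^2+u(y)g_N$ on $\cC_3$, where
\[
u=(1-\zeta)(\alpha^2+\nu^2|y|^2)+\zeta .
\]
Here $\zeta$ is a cutoff equal to $0$ for $|y|\leqslant1$ and to $1$ for $|y|\geqslant2$. We fix $\nu>0$ small and then take $\alpha\ll\nu$.

The function $u$ is positive with bounded Hessian, so $|\nabla u|\leqslant C\sqrt u$. Hence $|\nabla^l\Rm|\leqslant C_lu^{-1-l/2}$, with $C_l$ independent of $\alpha$ and $\nu$. The maximum of the curvature is comparable to $\alpha^{-2}$. The points where $|\Rm|\geqslant\eps\max|\Rm|$ lie in $\cC_{1/2}$ and are $\eps$-cylindrical. So Theorem \ref{thm:region} applies, and only these points can be singular. The derivative estimates with initial bounds give \eqref{eq:typeI} from the initial time on, with constants independent of $\alpha$ and $\nu$.

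Let $(z,y_0)$ be a singular point, and set $r^2=u(y_0)/(1-2k\nu^2)$. Then
\[
r^{-2}u(y_0+ry)=1+P_{a,b}(y),\qquad a=2\nu^2y_0/r,\quad b=\nu^2\operatorname{Id},
\]
and $|a|\leqslant2\nu$. By \eqref{eq:cut}, this chart is a state of size $\delta=2\max(|a|,\nu^2)$, whose coefficients are $a$ and $b$ up to $O(\delta^{10})$. Since its center is singular, Lemma \ref{lem:finite} gives $c\leqslant c_*$. Then \eqref{eq:singular} gives $|a|+|c|\leqslant C\delta^{9/5}$, which forces $\delta=2\nu^2$. Lemma \ref{lem:nondeg} now shows that the point is nondegenerate.

So this metric lies in the set of (3), and the proof of (3) gives the required neighborhood. The initial charts are embeddings. Proposition \ref{prop:step} and Lemma \ref{lem:recenter} only compose them with embeddings, so the singularity model is $\Sph^p\times\R^{n-p}$ itself.
\end{proof}

\appendix

\section{Derivation of the one-step estimate}\label{app}

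We justify the description of $V$ and the estimate \eqref{eq:contract}, and then prove Proposition \ref{prop:step}.

\subsection{The linearized flow}

Let $L_N=\Delta+2\Rm$ on $N$, so that $L_Ng_N=g_N$. If $N$ is not a sphere, this is its only nonnegative mode by assumption.

On the sphere, $L_N$ is negative on transverse traceless tensors and on the tensors $\Lie_Xg_N$ with $X$ divergence-free. If $\Delta u=-\lambda u$, then $ug_N$ and $\nabla^2u$ have eigenvalue $1-\lambda$. The first values of $\lambda$ are $0$, $\frac p{2(p-1)}$ and $\frac{p+1}{p-1}$. So the only further nonnegative modes are the $ug_N$ with $u$ a first eigenfunction. They are multiples of $\Lie_{\nabla u}g_N$, and their eigenvalue lies in $[0,\frac12)$.

On $\cC$, the operator $L_f$ preserves the vertical, mixed and horizontal blocks of a $2$-tensor. Along $N$ it acts on them as $L_N$, as the rough Laplacian on $1$-forms, and as the Laplacian on functions. The second of these is negative, since $\Ric>0$. Multiplication by a Hermite polynomial of degree $d$ in $y$ lowers the eigenvalue by $d/2$. This gives $V=V_1\oplus V_2$.

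Let $s(\tau)=e^{\tau L_f}s$. Then $(\partial_\tau-\Delta_f)|s|\leqslant\beta|s|$ for a constant $\beta=\beta(N)$, while
\[
\Delta_f\rho^m\leqslant-\tfrac m2\rho^m+C_m\rho^{m-2}.
\]
The maximum principle gives $|s(\tau)|\leqslant e^{C\tau}\rho^m\|s\|$. Suppose now that $\Pi s=0$. By the spectral gap and interior estimates, there is $\kappa\in(0,1]$ such that $|s(\tau)|\leqslant C_De^{-\kappa\tau}\|s\|$ on each $\cC_D$. Fix $m\geqslant\max(24,2\beta+4)$. Then $e^{-\kappa\tau}\rho^m$ is a supersolution outside some $\cC_D$, so $|s(\tau)|\leqslant Ce^{-\kappa\tau}\rho^m\|s\|$ everywhere.

Let $\psi_\tau(z,y)=(z,e^{\tau/2}y)$. Pulling back by $\psi_\tau$ removes the drift term, so local Schauder estimates are uniform on $\cC$. They give $\|s(\tau)\|\leqslant Ce^{-\kappa\tau}\|s\|$ for $\tau\geqslant1$, hence \eqref{eq:contract} for $\ell$ large. For arbitrary $s$, they bound two derivatives of $s(\tau)$ on $[0,\ell]$, and four derivatives at $\tau=\ell$, by $C\rho^m\|s\|$.

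\subsection{The Ricci--DeTurck flow of the truncated metric}

Consider a state as in Proposition \ref{prop:step}. The metrics $\psi_\tau^*g_\cC$ solve the rescaled Ricci flow $\partial_\tau g=g-2\Ric$. With this background, let $\hat g(\tau)$ be the Ricci--DeTurck flow
\[
\partial_\tau\hat g=\hat g-2\Ric(\hat g)+\Lie_W\hat g,\qquad W^l=\hat g^{ij}\big(\Gamma(\hat g)-\Gamma(\psi_\tau^*g_\cC)\big)^l_{ij},\qquad\hat g(0)=g_\cC+h .
\]
Write $\hat g(\tau)=\psi_\tau^*(g_\cC+H(\tau))$. Then
\[
\partial_\tau H=L_fH+\mathcal Q(H),\qquad\mathcal Q(H)=Q(H,H)+O\big(\|H\|_{C^2}^3\big),
\]
where $Q$ is a bilinear expression in $2$-jets with bounded coefficients. By \eqref{eq:sup}, Schauder estimates and the contraction principle, the solution exists on $[0,\ell]$ and satisfies
\begin{equation}\label{eq:deturck}
H=O(\delta^{9/10}),\qquad H-e^{\tau L_f}h=O(\delta^{9/5}).
\end{equation}
These bounds hold in $C^2(\cC)$ for all $\tau\in[0,\ell]$, and in every $C^l(\cC)$ at $\tau=\ell$. In particular,
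\begin{equation}\label{eq:expand}
H(\tau)=P_{e^{\tau/2}a,\,b}\;g_N+O(\delta^{3/2}\rho^m),
\end{equation}
with two derivatives for all $\tau$ and with four at $\tau=\ell$.

We now compute the quadratic term. Take $H=v(y)g_N$, and write $1+v=e^{2w}$. For the metric $dy^2+e^{2w}g_N$ we have $W=-p\nabla w$, and the vertical blocks of $\Ric$ and of the Lie derivative along $W$ are
\[
\tfrac12g_N-(\Delta w+p|\nabla w|^2)e^{2w}g_N\qquad\text{and}\qquad-2p|\nabla w|^2e^{2w}g_N .
\]
So the vertical block of $L_fH+\mathcal Q(H)$ is
\[
\Big(\Delta_fv+v-\frac{|\nabla v|^2}{1+v}\Big)g_N .
\]
For $v=P_{0,b}$ we have $|\nabla v|^2=P_{0,4b^2}+8\operatorname{tr}b^2$. Hence the $b$-component of $Q(vg_N,vg_N)$ is $-4b^2$.

The $b$-modes lie in the kernel of $L_f$. We project the equation onto them, insert \eqref{eq:expand} and integrate in $\tau$. The $b$-component of $H(\ell)$ is then
\begin{equation}\label{eq:bH}
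b-4\ell b^2+O\big(\delta|a|+\delta^{5/2}\big).
\end{equation}

\subsection{Comparison with the original flow}

Let $R=R(\delta)$, and let $\Psi_\tau$ be the flow of $-W$. It moves points by $O(\delta^{9/10})$. We have two solutions of the rescaled Ricci flow on $[0,\ell]$,
\[
g_1(\tau)=e^\tau r^{-2}\varphi^*g(\Theta-e^{-\tau}r^2),\qquad g_2(\tau)=\Psi_\tau^*\hat g(\tau),
\]
which agree on $\cC_{R/2}$ at $\tau=0$.

Since $c\leqslant c_*$, the times involved in $g_1$ are at most $-c_*r^2$. So \eqref{eq:typeI} bounds the curvature of $g_1$ and all its derivatives. The curvature of $g_2$ is bounded by \eqref{eq:deturck}, and all its derivatives are bounded on $\cC_{R/2-1}$ by \cite[Theorem 3.29]{mt07}. Both metrics are uniformly equivalent to $g_\cC$. Integrating the evolution equations of the two connections shows that all $g_2$-covariant derivatives of $G=g_1-g_2$ are bounded on $\cC_{R/2-1}$.

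We localize Kotschwar's energy argument \cite{kot14}. Let $\Gamma$ be the difference of the two connections, and $S$ the difference of the two $(3,1)$ curvature tensors. His pointwise computations give
\begin{gather*}
|\partial_\tau G|\leqslant C(|G|+|S|),\qquad|\partial_\tau\Gamma|\leqslant C(|G|+|\Gamma|+|\nabla S|),\\
|\partial_\tau S-\Delta S-\operatorname{div}Z|\leqslant C(|G|+|\Gamma|+|S|),
\end{gather*}
for a tensor $Z$ with $|Z|\leqslant C(|G|+|\Gamma|)$. Let $\zeta$ be a cutoff equal to $1$ on $\cC_{R/2-2}$ and supported in $\cC_{R/2-1}$, and let
\[
E(\tau)=\int\big(|G|^2+|\Gamma|^2+|S|^2\big)\,\zeta^2e^{-|y|}\,d\mu_{g_2}.
\]
We integrate by parts and absorb the terms containing $\nabla S$. This gives $E'\leqslant CE+CR^ke^{-R/2}$, with $E(0)=0$. So the squared $L^2$ norm of $G$ on $\cC_{R/4+1}$ is at most $CR^ke^{-R/4}$. Since $R$ is a negative power of $\delta$, interpolation with the derivative bounds yields
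\begin{equation}\label{eq:local}
|\nabla^l(g_1-g_2)|\leqslant C_l\,\delta^{10}\qquad\text{on }\cC_{R/4}\times[0,\ell].
\end{equation}

Set $\tilde\varphi=\varphi\circ\Psi_\ell^{-1}\circ\psi_\ell^{-1}$. Since $e^{\ell/2}\geqslant32$, this map is defined on $\cC_{4R}$. There, in every $C^l$,
\begin{equation}\label{eq:newchart}
e^\ell r^{-2}\tilde\varphi^*g(t')=g_\cC+H(\ell)+O(\delta^{10}).
\end{equation}

\begin{remark}\label{rem:intermediate}
Let $t=\Theta-e^{-\tau}r^2$ with $\tau\in[0,\ell]$. By \eqref{eq:expand} and \eqref{eq:local}, in the chart $\varphi\circ\Psi_\tau^{-1}\circ\psi_\tau^{-1}$ the metric $(\Theta-t)^{-1}g(t)$ equals $g_\cC+P_{e^{\tau/2}a,b}\,g_N+O(\delta^{3/2})$ in $C^2_{\rm loc}$. A translation of size $O(\delta^{9/10})$ centers this chart at $x$ and does not affect the formula.
\end{remark}

\subsection{Restoring the center, the gauge and the scale}

\begin{proof}[Proof of Proposition \ref{prop:step}]
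We have $x=\tilde\varphi(z_1,y_1)$ with $|y_1|\leqslant C\delta^{9/10}$. Compose $\tilde\varphi$ with the translation by $y_1$, and let $g_\cC+h^\sharp$ be the resulting metric in \eqref{eq:newchart}, on $\cC_{3R}$.

The translation changes the polynomial in \eqref{eq:expand} by an affine function with coefficients $O(\delta^{19/10})$. It changes the remainder by $O(\delta^{12/5})$ in the norm $\|\cdot\|$. Using \eqref{eq:deturck} and $\|\Pi s\|\leqslant\delta^2$, we obtain
\begin{equation}\label{eq:sharp}
h^\sharp=P_{e^{\ell/2}a,\,b}\;g_N+e^{\ell L_f}(s-\Pi s)+O(\delta^{9/5})
\end{equation}
in that norm. Moreover, by \eqref{eq:bH} and \eqref{eq:cut}, the $b$-component of $\chi_{\delta'}h^\sharp$ is $b-4\ell b^2+O(\delta|a|+\delta^{12/5})$. Here we use that $R(\delta')\leqslant2R$.

Let $v=\lambda g_\cC-\Lie_Xg_\cC$ be the $V_2$-component of $\chi_{\delta'}h^\sharp$. By \eqref{eq:sharp}, both $\lambda$ and $X\in\mathfrak X$ have size $O(\delta^{9/5})$. Let $\varphi'$ be the composition of the translated chart with the time-one map of $X$, and set $(r')^2=(1+\lambda)e^{-\ell}r^2$. The time-one map preserves $N\times\{0\}$, so $\varphi'$ is centered at $x$. This proves \eqref{eq:Theta} and the statement about $F$.

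Since $h^\sharp=O(\delta^{9/10})$ in every $C^l$, Taylor's formula gives
\[
h'=\chi_{\delta'}\big(h^\sharp-v+O(\delta^{27/10}\rho)\big),
\]
with all derivatives. This proves \eqref{eq:a}, \eqref{eq:b} and the last bound in \eqref{eq:s}. It also shows that $\|\Pi s'\|\leqslant C\delta^{27/10}<(\delta')^2$. Finally, \eqref{eq:sharp}, \eqref{eq:contract} and \eqref{eq:cut} give
\[
\|s'\|\leqslant\big(\tfrac1{10}+o(1)\big)\delta^{3/2}+C\delta^{31/20}+C\delta^{9/5}<(\delta/2)^{3/2}\leqslant(\delta')^{3/2}.\qedhere
\]
\end{proof}

\end{document}
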